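\documentclass[a4paper,11pt]{amsart}
\usepackage{mathpazo,amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbf R}
\newcommand{\K}{\mathbf K}
\newcommand{\A}{\mathbf A}
\newcommand{\calF}{\mathcal F}
\newcommand{\calX}{\mathcal X}
\newcommand{\G}{\Gamma}
\newcommand{\cat}{\textup{CAT(0)}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OO}{O}

\title[Boundary maps and superrigidity for buildings]{Boundary maps and superrigidity for lattices on two-dimensional Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

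\begin{document}

\begin{abstract}
Let $\G$ be a cocompact lattice on an irreducible Euclidean building $X$ of dimension two. We show that, for every isometric action of $\G$ on a complete \cat{} space, orbit maps are homotheties up to a sublinear error. When the ratio is positive, they extend to a continuous and Tits-isometric embedding of the whole building at infinity. This is the case for all non-elementary actions on spaces that are proper or of finite telescopic dimension. We deduce that a lattice on an exotic building of any of the types $\tilde A_2$, $\tilde C_2$, $\tilde G_2$ has no infinite linear quotient over any field, and no non-elementary representation in $\OO_\K(p,\infty)$. The proofs use random flats in place of an ambient algebraic group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lattices and their actions on spaces of non-positive curvature}

Margulis' superrigidity theorem \cite{Mar} describes the actions of a higher rank lattice on symmetric spaces and Bruhat--Tits buildings. One would like to know how much of it survives when the target is only assumed to be \cat{}. The infinite dimensional symmetric spaces of finite rank $\calX_\K(p,\infty)$, where $\K$ is $\R$, $\mathbf C$ or $\mathbf H$, are a first test case. Duchesne proved superrigidity for actions of cocompact lattices of higher rank Lie groups on them \cite{Duc15}. Duchesne, L\'ecureux and Pozzetti \cite{DLP} constructed measurable boundary maps for suitably dense actions on these spaces, and obtained rigidity by showing that the boundary maps of maximal representations preserve an incidence geometry at infinity.

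For general \cat{} targets, superrigidity is known for irreducible cocompact lattices in products \cite{Mon,GKM,CL}. For lattices on irreducible Euclidean buildings, harmonic maps yield fixed point theorems \cite{Wan,IN,Pan}, under a hypothesis that compares the links of the building with the tangent cones of the target.

In this paper we consider buildings of dimension two and arbitrary \cat{} targets. This is the one dimension greater than one in which there are \emph{exotic} irreducible buildings, those whose building at infinity is not Moufang. They do not come from algebraic groups over local fields (see \cite{Wei}), and their automorphism groups may be discrete.

Throughout, $X$ is a thick, locally finite Euclidean building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, and $\G$ is a group acting properly and cocompactly on $X$ by automorphisms.

\begin{theorem}\label{thm:main}
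Let $\G$ act by isometries on a complete \cat{} space $Y$. There is $\lambda\geq0$ such that, for all $x\in X$ and $y\in Y$,
\[
d_Y(y,\gamma y)=\lambda\, d_X(x,\gamma x)+o\big(d_X(x,\gamma x)\big)\qquad\text{as }\gamma\to\infty\text{ in }\G .
\]
In particular, the translation length in $Y$ of every element of $\G$ is $\lambda$ times its translation length in $X$.
\end{theorem}

Nothing is assumed about the dimension of $Y$, its local compactness or its local structure, and the thickness of $X$ need not be large. We call $\lambda$ the \emph{ratio} of the action. Recall that an action is \emph{elementary} if it fixes a point at infinity or preserves a flat, possibly of dimension zero. Together with results of \cite{Ize,HIJKW}, the theorem gives the following alternatives.

\begin{corollary}\label{cor:alt}
\leavevmode
\begin{enumerate}
\item If $Y$ is proper or has finite telescopic dimension, then either the action is elementary, or $\lambda>0$ and orbit maps are quasi-isometric embeddings.
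\item A homomorphism from $\G$ to a \cat{} group has finite image or is a quasi-isometric embedding.
\end{enumerate}
\end{corollary}

\subsection{Boundary maps and linear representations}

Boundary theory for \cat{} targets \cite{KM,Duc13,BDL,DLP} provides maps that are measurable and defined almost everywhere. In our situation much more is true.

\begin{theorem}\label{thm:bnd}
If $\lambda>0$, the orbit map extends to a $\G$-equivariant map $\phi\colon\partial X\to\partial Y$ which is continuous for the cone topologies and isometric for the angular metrics.
\end{theorem}

Thus the whole incidence geometry of $\partial X$ appears as a convex subset of $\partial Y$. When $Y$ is of algebraic origin, this forces $X$ to be so as well.

\begin{theorem}\label{thm:lin}
Assume that $X$ is exotic.
\begin{enumerate}
\item Every homomorphism $\G\to\GL_N(k)$, where $k$ is any field, has finite image.
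\item For every finite $p$, every representation $\G\to\OO_\K(p,\infty)$ is elementary.
\end{enumerate}
\end{theorem}

In type $\tilde A_2$, the first assertion is the theorem of Bader, Caprace and L\'ecureux \cite{BCL}, which is the closest earlier work. Their proof passes through the linearity of the projectivity group and a characterization of Moufang projective planes. To our knowledge, the assertion is new in types $\tilde C_2$ and $\tilde G_2$, and Theorems \ref{thm:main} and \ref{thm:bnd} are new in all three types, even when $X$ is a Bruhat--Tits building.

Theorem \ref{thm:main} is a statement about large scales. We leave open whether the error term can be removed.

\begin{question}
If $\lambda>0$ and $\G$ acts without fixed point at infinity on a space $Y$ of finite telescopic dimension, does $Y$ contain an invariant convex rescaled copy of $X$?
\end{question}

\subsection{Geometry of random flats}

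The translations of the model apartment act on the compact space of flats of $X$ modulo $\G$. Each invariant probability measure $\nu$ defines a Euclidean seminorm $N_\nu$ on the plane, which records the speed at which $\nu$-random flats move in $Y$. For the uniform measure, this seminorm is $\lambda|\cdot|$. The main step is to show that the same holds for \emph{every} $\nu$.

We do this by descending induction on the number of consecutive families of walls along which $\nu$ branches uniformly. Branching at random off a $\nu$-random flat increases this number, so the induction hypothesis gives upper bounds for distances in neighbouring flats. Convexity propagates these bounds, and the equalities known for generic flats, to lower bounds. The two kinds of bounds together determine $N_\nu$.

The uniform measure and the Hopf argument for singular flows originate in \cite{BCL}. The idea of controlling all invariant measures by successively gaining invariance along roots is borrowed from Brown, Fisher and Hurtado \cite{BFH}.

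\subsection*{Outline of the paper}
Section \ref{sec:flats} contains what we need about random flats. In Section \ref{sec:drift} we introduce the seminorms $N_\nu$ and the two ways of bounding distances. Theorem \ref{thm:main} is proved in Section \ref{sec:rigid}, Theorem \ref{thm:bnd} in Section \ref{sec:bnd}, and Theorem \ref{thm:lin} in Section \ref{sec:lin}.

\section{Flats in two-dimensional buildings}\label{sec:flats}

We refer to \cite{AB,Wei} for buildings. We use the complete system of apartments and call the chambers of $X$ \emph{alcoves}. The boundary $\Delta=\partial X$ is a thick generalized $m$-gon, with $m\in\{3,4,6\}$, whose \emph{chambers} have length $\theta=\pi/m$. Theorems \ref{thm:main} and \ref{thm:bnd} for a finite index subgroup imply them for $\G$, so in proving them we assume that $\G$ preserves types.

\subsection{Marked flats and uniform extensions}

Let $\A$ be the model apartment, with a special vertex as origin, and let $W=\Lambda\rtimes W_0$ be the affine Weyl group, $\Lambda$ being its translation lattice. Vertices of $X$ of the same type as the origin are called \emph{base vertices}. A vector is \emph{singular} if it is parallel to a wall. A \emph{labelling} is an enumeration $(v_i)_{i\in\mathbf Z/2m}$ of the singular unit vectors in cyclic order, with any starting point and either orientation. For $0\leq j-i\leq m$, we denote by $[i,j]$ the cone spanned by $v_i,\dots,v_j$.

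A \emph{half-plane} is always closed and bounded by a wall. By a \emph{convex set} of $\A$ we mean an intersection of half-planes with non-empty interior. A wall \emph{crosses} a convex set if it meets its interior.

A \emph{marked flat} is a type-preserving isometric embedding $F\colon\A\to X$. We write $\xi_i(F)\in\Delta$ for the endpoint of $F(\R_+v_i)$. Let $\calF$ be the space of marked flats. The quotient $\Omega=\G\backslash\calF$ is compact, and $W$ acts on it by precomposition. We identify measures on $\Omega$ with $\G$-invariant measures on $\calF$.

The building $X$ is regular \cite{Par1}: for each wall $M$ of $\A$, every panel of every $F(M)$ lies in the same number $q_M+1\geq3$ of alcoves. Let $C$ be convex, and let $d$ be an alcove outside $C$ that is adjacent to $C$ across a wall $M$. Then $M$ is the only wall that crosses the convex hull of $C\cup d$ without crossing $C$. Moreover $F|_C$ has exactly $q_M$ extensions to this hull, one for each possible image of $d$. This follows from the fact that $W$-isometric maps extend to apartments \cite[Theorem 5.73]{AB}.

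Let $C\subset C'$ be convex. If finitely many new walls cross $C'$, adding them one at a time shows that $F|_C$ has $\prod q_M$ extensions to $C'$, the product being over the new walls. The uniform distributions on these finite sets are therefore compatible, and define the \emph{uniform extension} of $F|_C$ to any convex set containing $C$. Summing the laws of the uniform extensions of all embeddings of one alcove, we obtain the \emph{uniform measure} $\mu$. Up to the constant that makes it a probability measure on $\Omega$, it satisfies
\begin{equation}\label{eq:mu}
\mu\{F : F|_C=F_0|_C\}=\prod_{M\text{ crossing }C}q_M^{-1}
\end{equation}
for all bounded convex $C$ and all $F_0\in\calF$. In particular $\mu$ is $W$-invariant.

\begin{definition}
Let $h$ be a half-plane. A random marked flat $F$, or its law, is \emph{$h$-free} if replacing $F$ by a uniform extension of $F|_h$ does not change the law.
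\end{definition}

This replacement is a Markov operator $P_h$ that preserves continuous functions, so being $h$-free passes to weak limits. A uniform extension of $F|_C$ to $\A$ is $h$-free for every $h\supset C$, and $\mu$ is $h$-free for every $h$, as one sees by exhausting $h$. There is a converse.

\begin{lemma}\label{lem:local}
Let $C\subset C'$ be convex. If $F$ is $h$-free for all half-planes $h$ that contain $C$ but not $C'$, then $F|_{C'}$ is a uniform extension of $F|_C$.
\end{lemma}

\begin{proof}
Add the new walls one at a time. When $M$ is added, the part already constructed lies in such a half-plane $h$ bounded by $M$. The image of the next alcove is uniformly distributed, even given $F|_h$.
\end{proof}

A \emph{random flat of law $\nu$}, where $\nu$ is a probability measure on $\Omega$, will be lifted to $\calF$ so that $x=F(0)$ lies in a fixed finite set of orbit representatives, uniformly among such lifts. This preserves $h$-freeness when $0\in h$. The letter $x$ will denote a vertex of this finite set, possibly random.

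\subsection{Walks in the building at infinity}

Each vertex $\xi$ of $\Delta$ has a \emph{panel tree} $T_\xi$, whose ends are the chambers containing $\xi$. If $\xi'$ is opposite to $\xi$, the union of the lines joining them is $\R\times T_\xi=\R\times T_{\xi'}$. The ends of this tree then correspond to the geodesics of $\Delta$ from $\xi$ to $\xi'$.

A base vertex $x$ projects to a vertex of $T_\xi$. Let $\pi_{x,\xi}$ be the visual probability measure seen from this vertex, regarded as a measure on the neighbours of $\xi$. It has no atoms. Changing $x$ to $y$ multiplies it by a density bounded in terms of $d(x,y)$.

A \emph{walk} is a Markov chain $\xi_0,\xi_1,\dots$ on the vertices of $\Delta$ with transition probabilities $\pi_{x,\xi}$. Its starting vertex is random, of a fixed type, with an arbitrary law. The \emph{germ} at $x$ of a chamber is the first alcove of the corresponding sector based at $x$. A path in $\Delta$ is \emph{straight} at $x$ if consecutive chambers have distinct germs at $x$. A \emph{straight walk} is defined like a walk, except that each step is conditioned to have a germ different from that of the previous chamber.

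\begin{lemma}\label{lem:straight}
Let $1\leq i\leq m$ and let $F$ be a uniform extension of its restriction to $[-i,0]$. Given this restriction, $\xi_0(F),\dots,\xi_{m+1-i}(F)$ is a straight walk continuing the chamber $(\xi_{-1}(F),\xi_0(F))$. Every path of length at most $m+1$ that is straight at $x$ lies in the boundary of a flat through $x$.
\end{lemma}

\begin{proof}
When the sector $[j,j+1]$ is added to the convex cone $[-i,j]$, the new walls are those parallel to $v_j$ on the side of that sector, starting with $\R v_j$. The choices made across them are the successive edges of a ray in the panel tree of $\xi_j(F)$. The only constraint is that this ray starts with a different edge from that of the previous sector.
\end{proof}

\begin{definition}
A random vertex of $\Delta$ has \emph{depth $k$} if its law is absolutely continuous with respect to that of $\xi_k$ for some walk. A random oriented chamber has \emph{depth $k$} if the same holds with $(\xi_{k-1},\xi_k)$ in place of $\xi_k$.
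\end{definition}

Depth $k+1$ implies depth $k$. The next lemma lets us move randomness from one end of a path to the other.

\begin{lemma}\label{lem:bridge}
Consider a random non-backtracking path of length $m-1+r$ between two given vertices of $\Delta$. For $i+j=r$, consider the following property: the joint law of the first $i$ steps and of the last $j$ steps, read backwards, is absolutely continuous with respect to that of two independent walks. This property does not depend on $(i,j)$.
\end{lemma}

\begin{proof}
These steps determine the path, since the rest of it has length $m-1$. To compare $(i,j)$ with $(i+1,j-1)$, condition on the first $i$ and the last $j-1$ steps. What remains is a geodesic between opposite vertices, that is, an end of their common panel tree. The two properties refer to two visual measures on this tree, and these are equivalent.
\end{proof}

Let $\omega_x$ be the \emph{harmonic measure} on the chambers of $\Delta$. It is obtained by choosing uniformly an alcove at $x$ and extending it uniformly to a sector. For base vertices $x$ and $y$, the measure $\omega_y$ is bounded by a multiple of $\omega_x$ \cite{Par2}.

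\begin{lemma}\label{lem:uac}
For every $\varepsilon>0$ there is $K$ such that, whatever the starting vertex, the law of the last chamber of a walk of length $m$ is at most $K\omega_x$ plus a measure of mass $\varepsilon$.
\end{lemma}

\begin{proof}
Prepend a chamber chosen according to $\pi_{x,\xi_0}$. Take $R$ so large that, with probability at least $1-\varepsilon$, any two consecutive chambers separate in their panel tree within distance $R$ of the projection of $x$. The paths of length $m+1$ with this property form a compact set. Each of them lies in an apartment of $\Delta$, hence is straight at some base vertex $y$. This is an open condition, so finitely many vertices $y$ suffice.

On the paths that are straight at $y$, the law of our walk is bounded by a multiple of the law of a straight walk based at $y$. By Lemmas \ref{lem:straight} and \ref{lem:local}, the last sector of the latter is a uniform extension of its germ, since no wall crosses two opposite sectors. Its law is therefore bounded by a multiple of $\omega_y$. None of the constants depends on $\xi_0$.
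\end{proof}

\subsection{Invariant measures}

An \emph{invariant measure} is a $\Lambda$-invariant probability measure on $\Omega$. Given a labelling, put $h_i=[i-m,i]$. Two half-planes are \emph{parallel} if one contains the other.

\begin{definition}
Let $0\leq k\leq m-1$. An invariant measure is \emph{$k$-free} for a labelling if it is $h$-free for every half-plane $h$ parallel to one of $h_0,\dots,h_{k-1}$.
\end{definition}

Let $F$ be a random flat whose law is $k$-free, with $k\geq1$. By Lemma \ref{lem:local}, it is a uniform extension of its restriction to $[k-1-m,0]$. Hence $\xi_0(F),\dots,\xi_k(F)$ is a straight walk. The law is also $k$-free for the \emph{reversed labelling} $v'_i=v_{m+k-1-i}$, because $h'_i=h_{k-1-i}$. In particular,
\begin{equation}\label{eq:two}
\xi_k(F)\text{ and }\xi_{m-1}(F)\text{ both have depth }k .
\end{equation}
This holds trivially for $k=0$.

\begin{proposition}\label{prop:erg}
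Every non-zero singular translation $\tau\in\Lambda$ is ergodic for $\mu$. The only $(m-1)$-free measure is $\mu$.
\end{proposition}

\begin{proof}
Let $\varphi\geq0$ be bounded and $\tau$-invariant, and let $h$ be a half-plane whose boundary $M$ is not parallel to $\tau$. As $n$ tends to one of $\pm\infty$, the half-planes $h+n\tau$ exhaust $\A$, so $P_{h+n\tau}\varphi\to\varphi$ in $L^2(\mu)$. The norm of the difference does not depend on $n$. Thus $P_h\varphi=\varphi$, that is, $\varphi$ depends only on $F|_h$. Likewise it depends only on the restriction of $F$ to the opposite half-plane.

Write $F$ as a pair $(A,B)$ of half-flats bounded by $F(M)$. By thickness, we can choose uniformly a third half-flat $B'$ that meets $A$ and $B$ only along $F(M)$. All the pairs below have laws absolutely continuous with respect to $\mu$, so almost surely
\[
\varphi(A,B)=\varphi(A,B')=\varphi(B,B')=\varphi(B,A).
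\]
Hence $\varphi$ is invariant under the reflection in $M$. Since $m\geq3$, these reflections generate $W$. It follows that $P_h\varphi=\varphi$ for every half-plane $h$. By Lemma \ref{lem:local} applied to $\varphi\mu$, the function $\varphi$ depends only on the image of one alcove. By $W$-invariance it takes equal values on adjacent alcoves, so it is constant.

Now let $\nu$ be $(m-1)$-free, and let $\tau\in\Lambda$ be a positive multiple of $v_{m-1}$. Let $\varphi$ be a function on $\Omega$ depending only on $F|_C$, with $C$ bounded and convex. Let $C'$ be the convex hull of the sets $C+n\tau$, $n\geq0$. A half-plane containing $C$ but not $C'$ is parallel to one of $h_0,\dots,h_{m-2}$. So, by Lemma \ref{lem:local} and \eqref{eq:mu}, the law of $F|_{C'}$ under $\nu$ is absolutely continuous with respect to its law under $\mu$. The forward Birkhoff averages of $\varphi$ along $\tau$ depend only on $F|_{C'}$. They therefore converge $\nu$-almost surely to $\int\varphi\,d\mu$, which gives $\int\varphi\,d\nu=\int\varphi\,d\mu$.
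\end{proof}

\section{Asymptotic cones and the drift}\label{sec:drift}

\subsection{The drift seminorms}

Let $\G$ act on a complete \cat{} space $Y$. Vertex stabilizers are finite, so they fix points of $Y$. Choosing equivariantly the images of the vertices, and coning geodesically in the order of the types, we get an equivariant Lipschitz map $f\colon X\to Y$.

We realize all random objects on one probability space, large enough for the auxiliary choices made below. The space $L^2(Y)$ of square integrable $Y$-valued random variables is \cat{}. Fix a sequence $t_n\to\infty$ and a non-principal ultrafilter. Let $Z$ be the ultralimit of the spaces $\frac1{t_n}L^2(Y)$, based at a constant. It is \cat{} as well; see \cite{BH} for the facts about \cat{} spaces that we use.

A random marked flat $F$ with $F(0)=x$, which may depend on $n$, defines a Lipschitz map
\[
\Phi_F\colon\A\to Z,\qquad \Phi_F(p)=\big(fF(t_np)\big)_n .
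\]
The point $\Phi_F(0)$ is the base point of $Z$. The restriction of $\Phi_F$ to a ray or a sector issuing from $0$ depends only on the corresponding random point or chamber of $\Delta$. So a random straight path $\xi_0,\dots,\xi_j$ with $j\leq m$ defines a map $\Phi$ on $[0,j]$. Distances between the points obtained in this way depend only on joint laws.

Let $\nu$ be an invariant measure. By subadditivity, and since $f$ is Lipschitz, the limit
\[
N_\nu(p)=\lim_{t\to\infty}\frac1t\,\big\|d\big(fF(0),fF(tp)\big)\big\|_{L^2(\nu)}
\]
exists and is a seminorm on $\A$. If $F$ has law $\nu$, then $d(\Phi_F(p),\Phi_F(p'))=N_\nu(p'-p)$. A normed space that embeds isometrically in a \cat{} space is Euclidean. Thus $N_\nu$ comes from a positive semi-definite bilinear form $Q_\nu$. We denote the corresponding angles by $\angle_\nu$.

The form $Q_\mu$ is invariant under the irreducible group $W_0$, so $N_\mu=\lambda|\cdot|$ for some $\lambda\geq0$. This is the ratio of Theorem \ref{thm:main}. After rescaling $Y$, \emph{we assume that $\lambda$ is $0$ or $1$}.

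For $a\in\Lambda$, Kingman's theorem shows that $\frac1n d(fF(0),fF(na))$ converges $\mu$-almost surely. The limit is a $\Lambda$-invariant function, because $f$ is Lipschitz, so it is constant by Proposition \ref{prop:erg}. Consequently, for all $p,p'\in\A$,
\begin{equation}\label{eq:generic}
\tfrac1t\, d\big(fF(tp),fF(tp')\big)\longrightarrow\lambda|p-p'|\quad\text{in $\mu$-measure.}
\end{equation}

\subsection{Upper bounds}

\begin{lemma}\label{lem:upper}
Let $F$ be a random marked flat with $F(0)=x$.
\begin{enumerate}
\item We have $d(\Phi_F(p),\Phi_F(p'))\leq\sup_\nu N_\nu(p'-p)$, where $\nu$ ranges over all invariant measures. Here $F$ may depend on $n$.
\item Assume that $F$ does not depend on $n$ and that $(\xi_{k-1}(F),\xi_k(F))$ has depth $k$, where $1\leq k\leq m-1$. If $p,p'\in[k-1,k]$, the supremum may be restricted to the measures that are $k$-free for the given labelling.
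\end{enumerate}
\end{lemma}

\begin{proof}
The seminorms $N_\nu$ are uniformly Lipschitz. So we may assume that $p'-p=sb$ with $b\in\Lambda$ and $s>0$, and in (2) that $p$ and $p'$ are interior to the sector. Choose $a_n\in\Lambda$ at bounded distance from $t_np$. Let $\nu_n$ be the average of the laws in $\Omega$ of the flats $F(\cdot+a_n+jb+a)$, where $0\leq j<st_n$ and $a\in\Lambda$ satisfies $|a|\leq\sqrt{t_n}$. The weak ultralimit $\nu$ of the $\nu_n$ is invariant.

Cut the segment into pieces equal to $Rb$, for a positive integer $R$, and average over the position of the cuts and over $a$. The triangle and Cauchy--Schwarz inequalities give
\[
d(\Phi_F(p),\Phi_F(p'))\leq\frac sR\,\big\|d\big(fF(0),fF(Rb)\big)\big\|_{L^2(\nu)} .
\]
Letting $R\to\infty$ bounds the left hand side by $N_\nu(p'-p)$. This proves (1).

For (2), prepend a random step to the walk in the definition of depth. The resulting path lies almost surely in an apartment, so it is straight at one of the countably many base vertices. By Lemma \ref{lem:straight}, the law of our chamber is absolutely continuous with respect to that of $(\xi_{k-1}(F'),\xi_k(F'))$, where $F'$ is a uniform extension of some random embedding of $[-1,0]$. Sectors with the same chamber at infinity are at finite distance from each other. By bounded convergence, we can thus compute the distance to be estimated with a flat $F$ whose law is absolutely continuous with respect to that of $F'$.

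Approximate the density in $L^1$ by a function of $F|_C$ with $C$ bounded. Up to an arbitrarily small error in total variation, $F$ is then $h$-free for all $h$ containing $C\cup[-1,0]$. For $0\leq i<k$, the half-plane $h_i$ contains $[-1,0]$ and is disjoint from the segment $[p,p']$. Hence, if $h$ is parallel to $h_i$ and $n$ is large, all the half-planes $h+a_n+jb+a$ contain $C\cup[-1,0]$. It follows that $\nu$ is $h$-free.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

In this subsection $\lambda=1$.

\begin{lemma}\label{lem:flat}
A $1$-Lipschitz map $\Phi$ from the Euclidean plane to a \cat{} space is isometric as soon as it is isometric on two distinct lines through the origin.
\end{lemma}

\begin{proof}
Use orthonormal coordinates $(s,t)$ in which the first line is $t=0$. The Busemann functions $B_\pm$ of its image satisfy $B_\pm(\Phi(s,t))\leq\mp s$ and $B_++B_-\geq0$, so equality holds. Thus all horizontal lines are mapped to parallel geodesics. In the splitting of the parallel set, $\Phi(s,t)=(s,c(t))$ for some curve $c$. The hypothesis on the second line says that $c$ is isometric.
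\end{proof}

Let $L$ be a random oriented singular line through $x$. We say that $L$ is \emph{stretched} if the associated map $\R\to Z$ is isometric.

We attach to $L^0=L$ a sequence of random lines and flats. Given $L^j$, with endpoints $\xi$ and $\xi'$, choose two ends of its panel tree according to $\pi_{x,\xi}$, conditioned to start with distinct edges. They define a marked flat $F^j$ with $F^j(0)=x$ and $L^j=F^j(\R v_0)$, for a suitable labelling. Put $L^{j+1}=F^j(\R v_1)$. We call $F^0,\dots,F^{m-1}$ the \emph{flats derived from $L$}. This construction has two useful properties.
\begin{itemize}
\item[(a)] The lines $F^j(\R v_1)$ and $F^j(\R v_{-1})$ have the same law.
\item[(b)] Given $L^j$, the pair of endpoints of $L^{j+1}$ has law at most $\frac32\,\pi_{x,\xi}\otimes\pi_{x,\xi'}$.
\end{itemize}
The flat $F^{m-1}$ is determined by its two opposite chambers corresponding to $[0,1]$ and $[m,m+1]$. By (b), their joint law is at most $(3/2)^m$ times that of the last chambers of two conditionally independent walks of length $m$. By \eqref{eq:mu}, the restriction of $\omega_x\otimes\omega_x$ to the pairs of opposite chambers that span a flat through $x$ is proportional to $\mu$ on $\{F(0)=x\}$. Lemma \ref{lem:uac} therefore gives a third property.
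\begin{itemize}
\item[(c)] For every $\varepsilon>0$ there is $K$, independent of the law of $L$, such that the law of $F^{m-1}$ is at most $K\mu$ plus a measure of mass $\varepsilon$.
\end{itemize}

\begin{proposition}\label{prop:propag}
Let $L$ be a random singular line through $x$, possibly depending on $n$. If $\Phi_{F^j}$ is $1$-Lipschitz for all the flats derived from $L$, then $L$ is stretched.
\end{proposition}

\begin{proof}
By (c) and \eqref{eq:generic}, the map $\Phi_{F^{m-1}}$ is isometric. If $\Phi_{F^{j+1}}$ is isometric, then $L^{j+1}$ is stretched. By (a), $\Phi_{F^j}$ is then isometric on $\R v_1$ and on $\R v_{-1}$. These lines are distinct because $m\geq3$, so $\Phi_{F^j}$ is isometric by Lemma \ref{lem:flat}. We conclude by descending induction.
\end{proof}

\section{Rigidity of the drift}\label{sec:rigid}

\begin{theorem}\label{thm:drift}
For every invariant measure $\nu$, we have $N_\nu=\lambda|\cdot|$.
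\end{theorem}

Let $(H_k)$ be the assertion that $N_\nu=\lambda|\cdot|$ for every measure $\nu$ that is $k$-free for some labelling. Proposition \ref{prop:erg} gives $(H_{m-1})$, and we want $(H_0)$. By Lemma \ref{lem:upper}, $(H_{k+1})$ implies that $\Phi$ is $\lambda$-Lipschitz on every sector of depth $k+1$, and hence on every ray of depth $k$.

This settles the case $\lambda=0$. Indeed, if $(H_{k+1})$ holds and $\nu$ is $k$-free, with $k\leq m-2$, then by \eqref{eq:two} the seminorm $N_\nu$ vanishes on the independent vectors $v_k$ and $v_{m-1}$. In the rest of the proof we assume that $\lambda=1$, and random objects do not depend on $n$.

\subsection{Stretched lines}

\begin{lemma}\label{lem:lines}
Assume $(H_{k+1})$. Let $\eta$ be a random vertex of depth $d$. Consider a random path of length $m$, straight at $x$, made of two paths of lengths $a$ and $b$ issuing from $\eta$. Assume that, given $\eta$, their joint law is absolutely continuous with respect to that of two independent walks. If $d+\min(a,b)\geq k$, then the line through $x$ joining the ends of the path is stretched.
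\end{lemma}

\begin{proof}
By (b), the ends of $L^j$ are reached from $\eta$ by two paths of lengths $a'=a+j$ and $b'=b+j$ with the same absolute continuity property. Each of the two half-flats of $F^j$ bounded by $L^j$ gives a geodesic of $\Delta$ between these ends, chosen according to a visual measure. Concatenating, we get a path of length $a'+m+b'$ from $\eta$ to $\eta$, which almost surely does not backtrack.

By Lemma \ref{lem:bridge}, the first $a'+b'+1$ steps of this path have a law absolutely continuous with respect to that of a walk from $\eta$. The same holds for its last $a'+b'+1$ steps, read backwards. Since $a'+b'\geq m$, each chamber of the middle geodesic occurs among one of these two sets of steps. With the appropriate orientation, it therefore has depth $d+\min(a,b)+1\geq k+1$. So $\Phi_{F^j}$ is $1$-Lipschitz on each of the $2m$ sectors, hence on $\A$. Proposition \ref{prop:propag} applies.
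\end{proof}

Taking $a=0$, we see that under $(H_{k+1})$ every ray of depth $k$ is mapped isometrically to $Z$. By \eqref{eq:two},
\begin{equation}\label{eq:unit}
(H_{k+1})\quad\Longrightarrow\quad N_\nu(v_k)=N_\nu(v_{m-1})=1\ \text{ for every $k$-free $\nu$.}
\end{equation}
This leaves one parameter of $Q_\nu$ undetermined. To find it we will use two devices.

First, suppose that $\Phi\colon[0,m]\to Z$ is isometric on the boundary line and $1$-Lipschitz on $[j,m]$. Let $B$ and $B'$ be the Busemann functions of $\Phi(\R_+v_0)$ and $\Phi(\R_+v_m)$ that vanish at $\Phi(0)$. Then $B(\Phi(rv_j))\geq-B'(\Phi(rv_j))\geq-r\cos j\theta$. If $\Phi$ is also isometric on $\R_+v_j$, the angle at infinity therefore satisfies
\begin{equation}\label{eq:angle}
\angle\big(\Phi(\R_+v_0),\Phi(\R_+v_j)\big)\geq j\theta .
\end{equation}

Second, consider a straight walk continuing a given chamber. Its \emph{twin} is another straight walk of the same length continuing the same chamber, chosen independently except that its first germ is conditioned to be different. This is possible by thickness. The two walks are exchangeable, and together they form a straight path.

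\subsection{Measures that are $(m-2)$-free}

\begin{proposition}\label{prop:m2}
The assertion $(H_{m-2})$ holds.
\end{proposition}

\begin{proof}
Let $k=m-2$, let $\nu$ be $k$-free and let $F$ have law $\nu$. Write $\xi_i=\xi_i(F)$. By \eqref{eq:unit}, $N_\nu(v_k)=N_\nu(v_{k+1})=1$. We have to show that $\psi=\angle_\nu(v_k,v_{k+1})$ equals $\theta$.

Let $F'$ be a uniform extension of $F|_{[k,k+1]}$. The vertices $\xi_k(F'),\xi_{k-1}(F'),\dots,\xi_{k-m}(F')$ form a straight walk from $\xi_k$. So $F'(\R v_k)$ is stretched, by Lemma \ref{lem:lines}. On the other side, the vertices $\xi_{k+1}(F'),\dots,\xi_{k+m}(F')$ form a straight walk from $\xi_{k+1}$, which has depth $k$. So $\Phi_{F'}$ is $1$-Lipschitz on $[k+1,k+m]$. By \eqref{eq:angle}, $\psi\geq\theta$.

Put $j=\lfloor m/2\rfloor$, and note that $j\leq k$. The vertex $\xi_{k-j}$ has depth $k-j$, and $\xi_{k-j},\dots,\xi_k$ is a straight walk. Let $\xi_k^*$ be the end of its twin. We get a straight path of length $2j$ from $\xi_k$ to $\xi_k^*$. If $m=3$, extend it beyond $\xi_k^*$ by one step of a straight walk; the added chamber has depth $k+1$. In all cases Lemma \ref{lem:lines} applies to the resulting path of length $m$. By \eqref{eq:angle}, the rays of $Z$ associated with $\xi_k$ and $\xi_k^*$ make an angle at least $2j\theta$ at infinity.

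If $m$ is even, $v_{k-j}$ is a positive multiple of $(\cos\theta)v_k-v_{k+1}$. If $m=3$, it equals $v_k-v_{k+1}$. In both cases $N_\nu(v_{k-j})>0$, so $\xi_{k-j}$ also gives a geodesic ray of $Z$. This ray makes the angle $\angle_\nu(v_{k-j},v_k)$ with each of the other two. Therefore
\[
\angle_\nu(v_{k-j},v_k)\geq j\theta .
\]
For even $m$ this says that $Q_\nu(v_{k-j},v_k)\leq0$, that is, $\cos\theta\leq\cos\psi$. For $m=3$ it says that $(\pi-\psi)/2\geq\pi/3$. In both cases $\psi\leq\theta$.
\end{proof}

\subsection{Singular directions}

The next step is only needed in types $\tilde C_2$ and $\tilde G_2$. It is a maximum principle.

\begin{proposition}\label{prop:sing}
Suppose that $m=2l$ is even. Then $N_\nu(v)\leq1$ for every invariant measure $\nu$ and every singular unit vector $v$.
\end{proposition}

\begin{proof}
Let $\sigma_k$ be the supremum of $N_\nu(v_0)$ over all labellings and all measures $\nu$ that are $k$-free for that labelling. We want to show that $\sigma=\sigma_0$ is at most $1$. Every random singular ray bounds a sector of depth $1$, so $\sigma=\sigma_1$ by Lemma \ref{lem:upper}. Since $l+1\geq m-2$, we know that $(H_{l+1})$ holds.

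Let $\nu$ be $1$-free with $N=N_\nu(v_0)>0$, and let $F$ have law $\nu$. Continue $\xi_0(F),\xi_1(F)$ by new random steps to a straight walk of length $l$. Let $\Phi$ be the associated map on $[0,l]$. By Lemma \ref{lem:lines}, the line joining the end of this walk to the end of its twin is stretched.

Let $B$ be the Busemann function of the geodesic ray $\Phi(\R_+v_0)$ that vanishes at $\Phi(0)$. By exchangeability, its restriction to the image of that line is even. It is also convex, so $B(\Phi(rv_l))\geq0$ for $r\geq0$. On the other hand, $B(\Phi(v_1))=-Q_\nu(v_0,v_1)/N$. Hence
\begin{equation}\label{eq:I}
Q_\nu(v_0,v_1)/N\leq\operatorname{length}\Phi(I),
\end{equation}
where $I$ is the segment from $v_1$ to $(\sin\theta)v_l$. This segment is parallel to $v_0$ and has length $\cos\theta$.

The same construction for the reversed labelling $v'_i=v_{m-i}$ gives a map $\Phi'$ and a segment $I'$ with $Q_\nu(-v_0,v_{m-1})/N\leq\operatorname{length}\Phi'(I')$. Add this to \eqref{eq:I} and use $v_1-v_{m-1}=2(\cos\theta)v_0$. We get
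\begin{equation}\label{eq:sum}
2N\cos\theta\leq\operatorname{length}\Phi(I)+\operatorname{length}\Phi'(I').
\end{equation}

By Lemma \ref{lem:upper}, the speed along $I$ is at most $\sigma$. It is at most $\sigma_l$ on the part of $I$ that lies in $[l-1,l]$, since this sector has depth $l$. That part is a proportion $\tan^2\theta$ of $I$. The same holds for $I'$. So $N\leq\sigma-(\sigma-\sigma_l)\tan^2\theta$. Taking the supremum over $\nu$ and the labelling gives $\sigma\leq\sigma_l$.

Now suppose that $\nu$ is $l$-free. Then $\xi_{m+l-1}(F),\dots,\xi_{m-1}(F)$ is a straight walk of length $l$. The segment $I'$ lies in sectors obtained by continuing this walk, so they have depth $l+1$. By $(H_{l+1})$, the speed along $I'$ is at most $1$, and \eqref{eq:sum} gives $2N\leq\sigma+1$. Thus $\sigma\leq\sigma_l\leq(\sigma+1)/2$, and $\sigma\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drift}]
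We know $(H_{m-2})$. Suppose that $1\leq k\leq m-3$, so that $m$ is even, and assume $(H_{k+1})$. Let $\nu$ be $k$-free. By \eqref{eq:unit}, the quadratic form $N_\nu^2-|\cdot|^2$ vanishes on the distinct lines $\R v_k$ and $\R v_{m-1}$. If it were not zero, it would take values of opposite signs at $v_0$ and $v_{k+1}$, which lie in adjacent components of the complement of these lines. This contradicts Proposition \ref{prop:sing}. By induction, $(H_1)$ holds for all three values of $m$.

Finally, every invariant measure is $0$-free for all labellings. By \eqref{eq:unit}, $N_\nu$ and $|\cdot|$ agree on $m\geq3$ lines, hence everywhere.
\end{proof}

\subsection{Superrigidity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:drift} and Lemma \ref{lem:upper}(1), the map $\Phi_F$ is $\lambda$-Lipschitz for every random flat $F$, even one that depends on $n$. If $\lambda=0$, all these maps are constant. If $\lambda=1$, Proposition \ref{prop:propag} shows that all singular lines through $x$ are stretched. So all the maps $\Phi_F$ are isometric, by Lemma \ref{lem:flat}.

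Let $\gamma_n\to\infty$ and take $t_n=d(x,\gamma_nx)$. Choose deterministic marked flats $F_n$ with $F_n(0)=x$ and $F_n(t_np_n)=\gamma_nx$, where $|p_n|=1$. What we have just proved shows that $d(f(x),\gamma_nf(x))/t_n$ tends to $\lambda$ along every non-principal ultrafilter. This is the required estimate, and other choices of $x$ and $y$ change it by a bounded amount. The statement on translation lengths follows by considering powers of an element.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alt}]
If $\lambda>0$, orbit maps are quasi-isometric embeddings. Suppose that $\lambda=0$. Then a symmetric, finitely supported, generating random walk on $\G$ has zero rate of escape in $Y$. By \cite{Ize}, if $Y$ is proper or of finite telescopic dimension, an action with this property fixes a point at infinity or preserves a flat. This proves (1).

For (2), let $Y$ be a space on which the target group acts geometrically. If $\lambda=0$, every element of the image has zero translation length, hence finite order. Every infinite subgroup of a \cat{} group contains an element of infinite order \cite{HIJKW}, so the image is finite.
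\end{proof}

\section{Boundary theory}\label{sec:bnd}

In this section $\lambda=1$. A ray that is isometric up to a sublinear error may spiral, so Theorem \ref{thm:bnd} is not a formal consequence of Theorem \ref{thm:main}. We propagate convergence from generic rays to all rays, using the derived flats once more.

For any point $\xi\in\partial X$, let $\rho_\xi$ be the ray from $x$ to $\xi$. For $s\geq t>0$, let $z_\xi(t,s)$ be the point at proportion $t/s$ along the segment from $f(x)$ to $f(\rho_\xi(s))$.

\begin{proposition}\label{prop:track}
We have $d\big(z_\xi(t,s),f(\rho_\xi(t))\big)=o(t)$ as $t\to\infty$, uniformly in $\xi\in\partial X$ and $s\geq t$.
\end{proposition}

\begin{proof}
Let $s_n\geq t_n\to\infty$. For a random flat $F$ with $F(0)=x$, possibly depending on $n$, let $\Psi_F(p)\in Z$ be given by the points at proportion $t_n/s_n$ along the segments from $f(x)$ to $fF(s_np)$. It suffices to show that $\Psi_F=\Phi_F$ for all $F$.

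By Theorem \ref{thm:main} and the convexity of the metric, $\Psi_F$ is $1$-Lipschitz. Since $\Phi_F$ is isometric and $Z$ is uniquely geodesic, the set where the two maps agree is convex. So they agree everywhere as soon as they agree on two distinct lines through $0$.

Let $\tau\in\Lambda$ be singular and non-zero. The theorem of Karlsson and Margulis \cite[Theorem 2.1]{KM} says that an integrable ergodic cocycle of isometries of $Y$ with positive drift almost surely follows a geodesic ray up to a sublinear error. Thus, for $\mu$-almost every $F$, there is a ray $c$ issuing from $fF(0)$ such that $d(c(t|\tau|),fF(t\tau))=o(t)$. By convexity, the point at proportion $t/s$ from $fF(0)$ to $fF(s\tau)$ is within $\frac ts\,o(s)+o(t)$ of $fF(t\tau)$. This is $o(t)$, uniformly in $s\geq t$.

Now let $L$ be any singular line through $x$, possibly random and depending on $n$. By the previous paragraph and property (c) of \S\ref{sec:lower}, we have $\Psi_{F^{m-1}}=\Phi_{F^{m-1}}$. By (a) and descending induction, $\Psi_{F^j}=\Phi_{F^j}$ for all $j$. In particular the two maps agree along $L$. As $L$ is arbitrary, they agree on every flat.
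\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bnd}]
For $s\geq t\geq R$, convexity gives
\[
d\big(z_\xi(R,s),z_\xi(R,t)\big)\leq\frac Rt\,d\big(z_\xi(t,s),f(\rho_\xi(t))\big).
\]
By Proposition \ref{prop:track} and completeness, $z_\xi(R,s)$ converges as $s\to\infty$ to a point $c_\xi(R)$, uniformly in $\xi$. By Theorem \ref{thm:main}, $c_\xi$ is a unit speed geodesic ray. Let $\phi(\xi)$ be its endpoint. The uniform convergence shows that $\phi$ is continuous and extends $f$ continuously. It also extends every map at bounded distance from $f$, and is therefore equivariant.

Letting $s\to\infty$ in Proposition \ref{prop:track} gives $d(c_\xi(t),f(\rho_\xi(t)))=o(t)$. Hence
\[
2\sin\tfrac12\angle\big(\phi(\xi),\phi(\eta)\big)=\lim_{t\to\infty}\frac{d(c_\xi(t),c_\eta(t))}t=\lim_{t\to\infty}\frac{d(\rho_\xi(t),\rho_\eta(t))}t=2\sin\tfrac12\angle(\xi,\eta).\qedhere
\]
\end{proof}

\section{Linear representations}\label{sec:lin}

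\subsection{Convex polygons are Moufang}

A \emph{root} of $\Delta$ is a geodesic of length $\pi$ between opposite vertices. Recall that $\Delta$ is \emph{Moufang} if, for every root, the automorphisms that fix all chambers through its interior vertices act transitively on the apartments containing it.

Let $Y$ be either the extended Bruhat--Tits building or the symmetric space of $G=\GL(V)$, where $V$ is a finite dimensional vector space over a local field, or the space $\calX_\K(p,\infty)$, with $G=\OO_\K(p,\infty)$ acting on its Hilbert space $V$. The points of the Euclidean cone over $\partial Y$ are filtrations of $V$ indexed by $\R$. In the second case they are the self-dual filtrations associated with weighted isotropic flags. We need two standard facts.
\begin{itemize}
\item A Euclidean plane $E$ through the origin of this cone comes from a finite grading $V=\bigoplus_{\chi\in E^*}V_\chi$, self-dual in the second case. The point $e\in E$ is the filtration $t\mapsto\bigoplus_{\chi(e)\geq t}V_\chi$. Indeed, a round circle in a spherical building lies in an apartment \cite[Proposition 3.9.1]{KL}. For $\calX_\K(p,\infty)$ we also use that finitely many boundary points lie in the boundary of a standard finite dimensional subspace \cite[Proposition 2.6]{Duc13}.
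\item If $u\in G$ preserves a filtration and acts trivially on the associated graded space, then it preserves every refinement of the underlying flag. So it fixes a neighbourhood of the corresponding point for the angular metric.
\end{itemize}

The following proposition is classical for subbuildings of full dimension. Here $\partial Y$ may have larger dimension than $\Delta$, and the embedding need not be simplicial.

\begin{proposition}\label{prop:moufang}
If $\Delta$ embeds isometrically in $\partial Y$, then $\Delta$ is Moufang.
\end{proposition}

\begin{proof}
We identify $\Delta$ with its image. It contains every geodesic of length less than $\pi$ between two of its points. Let $A$ and $A'$ be apartments of $\Delta$ containing a given root. Parametrize the cones over them by one plane $E$, so that the parametrizations agree on a half-plane $\{\alpha\geq0\}$, with $\alpha\in E^*$. We obtain gradings $(V_\chi)$ and $(V'_\chi)$ that define the same filtration at each point of this half-plane. In particular they have the same weights.

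Choose $e_0$ with $\alpha(e_0)>0$ at which the weights take distinct values. Let $u$ be the unique linear map that sends each $V_\chi$ to $V'_\chi$ and induces the identity on the graded space of $e_0$. In the self-dual case, the inverse of the adjoint of $u$ has the same properties, so $u$ preserves the form. Thus $u\in G$, it fixes the root, and $uA=A'$.

Since $u$ preserves the filtrations of the whole half-plane, its component $V_\chi\to V_{\chi'}$ vanishes unless $\chi'-\chi\in\R_+\alpha$. Its diagonal components are the identity. So $u$ acts trivially on the graded space of every $e$ with $\alpha(e)>0$. It therefore fixes a neighbourhood of each interior point of the root.

Let $\xi$ be an interior vertex of the root, $\xi'$ its opposite in $A'$, and $c$ a chamber of $\Delta$ through $\xi$. The chamber $c$ extends in $\Delta$ to a geodesic from $\xi$ to $\xi'$, and $uc$ extends to one in $u\Delta$. These geodesics agree near $\xi$. They coincide, by uniqueness of geodesics of length less than $\pi$. Hence $uc=c$.

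It remains to show that $u\Delta=\Delta$, which we do by the argument of Tits' rigidity theorem. Put $C=\Delta\cap u\Delta$. Call a vertex of $\Delta$ \emph{full} if all chambers through it lie in $C$, and a chamber full if both its vertices are. By convexity, a vertex of $C$ opposite to a full vertex is full. Since $m\geq3$, the root has two adjacent interior vertices. So there is a full chamber $c$ that has an opposite chamber $c'$ in $C$, and $c'$ is full too.

Let $c_1$ be adjacent to $c$. By thickness, some chamber $c''$ equal or adjacent to $c'$ is opposite to both $c$ and $c_1$. Then $c''$ lies in $C$, so it is full. Hence $c_1$ is full, and it has an opposite chamber in $C$. By connectedness, $\Delta\subset C$. The same argument in $u\Delta$ gives $u\Delta\subset C$. Thus $u$ induces the required automorphism of $\Delta$.
\end{proof}

\subsection{Lattices on exotic buildings}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
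By Theorem \ref{thm:bnd} and Proposition \ref{prop:moufang}, every action of $\G$ on one of the spaces $Y$ above has ratio zero. The space $\calX_\K(p,\infty)$ has finite telescopic dimension \cite{Duc13}, so (2) follows from Corollary \ref{cor:alt}.

Let $\rho\colon\G\to\GL_N(k)$ be a homomorphism. Since $\G$ is finitely generated, we may assume that $k$ is a finitely generated field. Suppose that some $\rho(\gamma)$ has an eigenvalue $t$ that is not a root of unity. By \cite[Lemma 4.1]{Tit}, the field $k(t)$ embeds in a local field in which $|t|\neq1$. Then $\gamma$ has positive translation length on the associated space $Y$, which contradicts Theorem \ref{thm:main}.

So all eigenvalues are roots of unity of degree at most $N$ over $k$. There are finitely many of these. Hence the Zariski closure of $\rho(\G)$ contains no non-trivial torus, its identity component is unipotent, and $\rho(\G)$ is virtually nilpotent. If $\rho(\G)$ were infinite, a finite index subgroup of $\G$ would map onto $\mathbf Z$. This subgroup would act on $\R$ with positive ratio, and Theorem \ref{thm:bnd} would embed $\partial X$ in a set with two points. So $\rho(\G)$ is finite.
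\end{proof}

\end{document}
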